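# Simplicity and ideal structure of twisted étale groupoid C\*-algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Armstrong, Brownlowe and Sims proved that the twisted C\*-algebra of a minimal Deaconu–Renault groupoid is simple if and only if a "spectral action" is minimal. We extend their theorem to every twist over every second-countable Hausdorff étale groupoid, amenable or not. For amenable groupoids we also determine the topology of the primitive ideal space, with no restriction on the isotropy groups. This is new even without a twist. Finally, we construct a simple twisted group C\*-algebra with more than one trace, answering a question of Bédos and Omland.

## 1. Introduction

Throughout, $G$ is a second-countable locally compact Hausdorff étale groupoid with unit space $X\neq\emptyset$. We fix a twist $L$, that is, a Fell line bundle over $G$. Continuous 2-cocycles give the topologically trivial twists.

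### The best previous results

*Simplicity.* Armstrong, Brownlowe and Sims [ABS, Theorem 6.1] treat a minimal Deaconu–Renault groupoid $G_T$ with a 2-cocycle $\sigma$. They prove that $C^*(G_T,\sigma)$ is simple if and only if $G_T$ acts minimally on $\operatorname{Prim}C^*(\mathcal I_T,\sigma)$, where $\mathcal I_T$ is the interior of the isotropy.

For general twists, Armstrong [Arm] showed that the interior of the isotropy detects ideals. This gives no information when $G$ is a group. Bryder and Kennedy [BK] reduced simplicity of $C_r^*(\Gamma,\sigma)$ to invariant ideals for a normal subgroup, provided that the quotient group is C\*-simple.

Without a twist, simplicity was characterised by Kennedy, Kim, Li, Raum and Ursu [KKLRU]. Recently Bray and Kennedy [BrK] and Boldrini [Bol] characterised it, for compact $X$, by minimality and C\*-simplicity of generic isotropy groups. The twisted analogue of that criterion already fails for the crossed products in [ABS, §7].

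*Ideal structure.* For amenable $G$, every primitive ideal of $C^*(G)$ is induced from an isotropy group [IW]; see also [Ren]. Christensen and Neshveyev described the topology of $\operatorname{Prim}C^*(G)$ for abelian isotropy [CN1]. They then did so for a class of isotropy groups containing those of local polynomial growth [CN2]. For FC-hypercentral isotropy they obtained a sharper criterion, in the spirit of a conjecture of Baggett [Bag]. These results are untwisted. The introduction of [CN3], from May 2026, records that a general description is still missing.

### New results

Let $\operatorname{Sub}(G)$ be the space of subgroups of isotropy groups, with the Fell topology. It carries the étale group bundle
$$N=\{(g,S): S\in\operatorname{Sub}(G),\ g\in S\}.$$
Following Fell [Fel] and [CN2], we use the space
$$\mathcal P=\operatorname{Prim}C^*(N,L)=\{(S,P): S\in\operatorname{Sub}(G),\ P\in\operatorname{Prim}C^*(S,L)\}.$$
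The groupoid $G$ acts on $\operatorname{Sub}(G)$ and on $\mathcal P$ by conjugation. A *uniformly recurrent subgroup* (URS) is a minimal nonempty closed invariant subset of $\operatorname{Sub}(G)$.

**Theorem A.**

(a) *If $G$ is minimal, there is a unique URS $\mathcal F$ with the following properties.*

- (F1) *The amenable groups are comeagre in $\mathcal F$.*
- (F2) *If a URS has an amenable member, then each of its members is contained in a member of $\mathcal F$.*

*Let $\mathcal P_{\mathcal F}$ be the closure in $\mathcal P$ of $\{(S,P): S\in\mathcal F\text{ amenable}\}$.*

(b) *The algebra $C_r^*(G,L)$ is simple if and only if $G$ is minimal and acts minimally on $\mathcal P_{\mathcal F}$.*

For Deaconu–Renault groupoids, the action in (b) is the spectral action of [ABS]; see Section 4.

Let $\mathcal P_0\subseteq\mathcal P$ be the set of pairs $(G_x^x,J)$, which we write as $(x,J)$. Let $\operatorname{Ind}(x,J)\in\operatorname{Prim}C^*(G,L)$ be the induced ideal. For $\Omega\subseteq\mathcal P_0$, with closure $\overline\Omega$ in $\mathcal P$, put
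$$\Omega^\sharp=\{(x,J)\in\mathcal P_0:\ \operatorname{Ind}_S^{G_x^x}P\subseteq J\text{ for some }(S,P)\in\overline\Omega\text{ with }S\le G_x^x\}.$$

**Theorem B.**

(a) *Let $\Omega\subseteq\mathcal P_0$ be invariant, and let $(x,J)\in\mathcal P_0$ with $G_x^x$ amenable. Then $\operatorname{Ind}(x,J)$ lies in the closure of $\operatorname{Ind}\Omega$ if and only if $(x,J)\in\Omega^\sharp$.*

(b) *Suppose that $G$ is amenable. Then $\operatorname{Ind}\colon\mathcal P_0\to\operatorname{Prim}C^*(G,L)$ is onto. The map $\Omega\mapsto\bigcap_{\omega\in\Omega}\operatorname{Ind}\omega$ is an order-reversing bijection from the invariant sets $\Omega\subseteq\mathcal P_0$ with $\Omega=\Omega^\sharp$ onto the ideals of $C^*(G,L)$.*

This improves [CN2, Theorem A] in three ways. It removes the growth hypothesis, it allows twists, and it replaces an intersection over all limit pairs $(S,P)$ by a single pair. Surjectivity in (b) is the Effros–Hahn theorem. We do not claim it as new, but we include a proof that covers twists.

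For abelian isotropy the answer is explicit. Put
$$Z_x=\{g\in G_x^x: L_g\text{ commutes with }L_h\text{ for all }h\in G_x^x\}.$$

**Theorem C.** *Let $G$ be amenable with abelian isotropy groups. Then $\mathcal P_0$ is the set of pairs $(x,\chi)$ with $\chi$ a character of $C^*(Z_x,L)$. For invariant $\Omega\subseteq\mathcal P_0$, the ideal $\operatorname{Ind}(x,\chi)$ lies in the closure of $\operatorname{Ind}\Omega$ if and only if some sequence $(x_n,\chi_n)$ in $\Omega$ satisfies the following condition.*

(∗) *We have $x_n\to x$. Moreover, $\chi_n(v_n)\to\chi(v)$ whenever, along a subsequence, vectors $v_n\in L|_{Z_{x_n}}$ converge in $L$ to some $v\in L|_{Z_x}$.*

This determines all ideals of all the algebras considered in [ABS], without assuming minimality.

Untwisted C\*-simplicity of a group implies uniqueness of the trace [BKKO]. Bédos and Omland asked whether this persists with a twist [BO, §2.3 and Question 2.2]. It does not.

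**Theorem D.** *There are a countable locally finite group $\Gamma$ and a $\{\pm1\}$-valued 2-cocycle $\sigma$ such that $C_r^*(\Gamma,\sigma)$ is simple and has more than one tracial state.*

Theorems A and B take the projective representation theory of amenable subgroups as input. They therefore say nothing new when $G$ is itself an amenable group.

*Sources of the methods.* Section 3 adapts the boundary theory of Furstenberg and Glasner [Gla], developed for groupoids in [Bor, KKLRU]. For groups, $\mathcal F$ is the Furstenberg URS of Le Boudec and Matte Bon [LM]. Moving states towards point masses is a technique from [BKKO]. Maximal ideals of untwisted group algebras were related to boundary stabilisers in [BBLS]. Lemma 5.2 is a groupoid form of a classical fact about amenable quotients (compare [Gre]). The new step in Theorem B is to apply that fact over the space of subgroups, where $N$ is normal.

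## 2. Preliminaries

We drop $L$ from the notation. All convolution algebras are twisted by the appropriate restriction or pull-back of $L$, unless we say "scalar". Ideals are closed and two-sided, and representations are nondegenerate.

A continuous section is *elementary* if it has compact support in an open bisection over which $L$ is trivial. Elementary sections span $C_c(G)$, and their C\*-norm is the supremum norm.

We use the following standard facts.

1. For a separable C\*-algebra, $\operatorname{Prim}$ is a second-countable Baire space on which $P\mapsto\|a+P\|$ is lower semicontinuous [Dix, §§3.3–3.4].

2. The groupoid $G$ is amenable if and only if there are compactly supported continuous scalar functions $\xi_n\ge0$ with $\sum_{h\in G^x}\xi_n(h)^2\le1$ for all $x$, and
$$\sum_{h\in G^{r(g)}}\xi_n(h)\xi_n(g^{-1}h)\to1$$
uniformly on compact sets. In that case the isotropy groups are amenable [AR], and the full and reduced twisted algebras agree [SW].

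3. The space $\operatorname{Sub}(G)$ is second-countable, locally compact and Hausdorff. The map $p$ sending a subgroup to its unit is proper. We have $S_i\to S$ if and only if $p(S_i)\to p(S)$ and, whenever $g_i\to g$ with $s(g_i)=p(S_i)$, eventually $g_i\in S_i\Leftrightarrow g\in S$ [CN2, §1.3].

### Induction

Let $S\le G_x^x$, and let $\rho$ represent $C^*(S)$ on $V$ with kernel $P$. The induced representation acts by convolution on the completion of $C_c(G_x)\otimes_{C_c(S)}V$, which is $\bigoplus_{gS\in G_x/S}L_g\otimes V$. The summand $V$ at the trivial coset is cyclic, and $f$ compresses on it to $\rho(f|_S)$.

Hence restriction extends to a completely positive contraction $\vartheta_S\colon C^*(G)\to C^*(S)$. The kernel of the induced representation is
$$\operatorname{Ind}_S^GP=\{a:\vartheta_S(cad)\in P\text{ for all }c,d\in C^*(G)\}.$$
Induction preserves inclusions, is unchanged by conjugation, and can be performed in stages.

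If $S=G_x^x$, the projection onto $V$ is the spectral projection of $C_0(X)$ at $x$. Since $V$ is cyclic, irreducible representations of $G_x^x$ therefore induce irreducibly.

### Flows

A *flow* is a locally compact Hausdorff $G$-space $Y$, not necessarily second-countable, whose anchor map $p\colon Y\to X$ is proper. A *subflow* is a closed invariant subset. A *flow map* is a continuous equivariant map over $X$. Flow maps are proper, so they carry subflows to subflows.

For a flow $Y$, the formula $j(f)(g,y)=f(g)$ defines a homomorphism $j\colon C_c(G)\to C_c(G\ltimes Y)$. It extends to nondegenerate homomorphisms of the full and of the reduced algebras. If $p$ is onto, comparison of regular representations shows that it is injective on the reduced algebra. The products $j(f)\phi$ with $\phi\in C_c(Y)$ span $C_c(G\ltimes Y)$, and so do the products $\phi j(f)$.

### The subgroup algebra

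Put
$$H=G\ltimes\operatorname{Sub}(G),\qquad A=C^*(G),\qquad\widetilde A=C^*(H),\qquad B=C^*(N).$$
The bundle $N$ is a clopen normal subgroupoid of $H$. The algebra $C_0(\operatorname{Sub}(G))$ is central in $B$, and the fibre of $B$ at $S$ is $C^*(S)$. Write $b(S)$ for the image of $b$ in this fibre.

We regard $S$ also as the subgroup $S\times\{S\}$ of $H$. Since $\|b\|=\sup_S\|b(S)\|$, restriction to $N$ extends to a contraction $E\colon\widetilde A\to B$ with $E(a)(S)=\vartheta_S(a)$. It is a left inverse of the natural map $B\to\widetilde A$. So $B\subseteq\widetilde A$, and $E$ is a conditional expectation.

For $\Omega\subseteq\mathcal P=\operatorname{Prim}B$, put
$$K_\Omega=\bigcap_{\omega\in\Omega}\omega,\qquad \widetilde I_\Omega=\bigcap_{(S,P)\in\Omega}\operatorname{Ind}_S^HP,\qquad I_\Omega=\bigcap_{(S,P)\in\Omega}\operatorname{Ind}_S^GP.$$
The source fibre $H_S$ is a copy of $G_{p(S)}$, so $(\operatorname{Ind}_S^H\rho)\circ j=\operatorname{Ind}_S^G\rho$. Thus
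$$I_\Omega=j^{-1}(\widetilde I_\Omega),\qquad\widetilde I_\Omega=\{a:E(cad)\in K_\Omega\text{ for all }c,d\in\widetilde A\}.\tag{1}$$
In particular, $I_\Omega$ and $\widetilde I_\Omega$ depend only on the closure of $G\Omega$. The restriction of $\operatorname{Ind}_S^H\rho$ to $B$ is a direct sum of conjugates of $\rho$. Hence
$$K_\Omega\subseteq\widetilde I_\Omega\quad\text{if $\Omega$ is invariant.}\tag{2}$$

Call an ideal $K$ of $B$ *invariant* if $u^*Ku\subseteq K$ for all elementary $u\in C_c(H)$.

**Lemma 2.1.** *An ideal $K$ of $B$ is invariant if and only if its hull is invariant. In that case the closed span of $K\widetilde A$ is an ideal of $\widetilde A$. In $\mathcal P$, closures of invariant sets are invariant, and $GU$ is open whenever $U$ is open.*

*Proof.* Let $u$ be elementary and $b\in B$. Then $u^*bu\in B$. If $u(h)\ne0$ for an arrow $h$ with source $S$, then
$$(u^*bu)(S)=u(h)^*\,b(r(h))\,u(h).$$
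If there is no such arrow, then $(u^*bu)(S)=0$. So invariant ideals have invariant hulls, and $K_\Omega$ is invariant for every invariant $\Omega$. This proves the first assertion and the assertion about closures. Applying the latter to $\mathcal P\setminus GU$ shows that this set is closed.

Let $K$ be invariant and $b\in K$. Since $u^*u$ is central in $B$, for $n\ge1$ we have
$$u(u^*u)^nb=(ubu^*)\,u(u^*u)^{n-1}\in K\widetilde A.$$
The element $u$ lies in the closed span of the $u(u^*u)^n$ with $n\ge1$. So $ub$ lies in the closed span of $K\widetilde A$, which is therefore a two-sided ideal. ∎

## 3. Proof of Theorem A(a)

Assume that $G$ is minimal. Every nonempty flow then has nonempty compact fibres over all of $X$. By Zorn's lemma it contains a minimal nonempty subflow.

For a flow $Y$, let $M(Y)$ be the set of Radon probability measures on $Y$ concentrated on a single fibre, with the weak\* topology. This is again a flow. The barycentre map $\operatorname{bar}\colon M(M(Y))\to M(Y)$ is a flow map.

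A nonempty flow $Y$ is a *boundary* if every nonempty subflow of $M(Y)$ contains all point masses. A boundary is minimal. Its image under a flow map is a boundary, because measures lift along surjections of compact fibres.

**Lemma 3.1.** *If $Y$ is a nonempty flow, then $M(Y)$ has a subflow that is a boundary.*

*Proof.* Choose $C\subseteq M(Y)$ minimal among the nonempty subflows with convex fibres. If $D\subseteq C$ is any nonempty subflow, then $\operatorname{bar}(M(D))=C$ by minimality. By Milman's converse to the Krein–Milman theorem, $D$ contains the extreme points of every fibre $C_x$.

Let $\partial\subseteq C$ be a minimal subflow, and let $D'\subseteq M(\partial)$ be a nonempty subflow. Then $\operatorname{bar}(D')$ contains an extreme point $z$ of some $C_x$. The only probability measure on $C_x$ with barycentre $z$ is $\delta_z$. So $D'$ contains a point mass. Since $\partial$ is minimal, $D'$ contains them all. ∎

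Fix $x_0\in X$. Extend $r\colon G_{x_0}\to X$ to a map from the Stone–Čech compactification $\beta G_{x_0}$ to $X\cup\{\infty\}$. Let $Y_0$ be the preimage of $X$. It is open in $\beta G_{x_0}$, so closures of open sets in $Y_0$ are open. The resulting map $p\colon Y_0\to X$ is proper.

Left multiplication by an open bisection $W$ is a partial bijection of $G_{x_0}$. It extends to a homeomorphism $p^{-1}(s(W))\to p^{-1}(r(W))$, and these maps make $Y_0$ a flow. For any flow $Y$ and any $y$ over $x_0$, the map $g\mapsto gy$ extends, by properness, to a flow map $Y_0\to Y$.

Choose a boundary $\partial\subseteq M(Y_0)$ and a flow map $q\colon Y_0\to\partial$. Write $\mu_z$ for $z\in\partial$ viewed as a measure on $Y_0$. The flow map $z\mapsto\frac12(\delta_z+q_*\mu_z)$ has minimal image in $M(\partial)$. That image must consist of point masses, so
$$\mu_z(q^{-1}(z))=1\qquad(z\in\partial).\tag{3}$$

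**Lemma 3.2.** *The stabiliser map $z\mapsto S_z=\{g:gz=z\}$ is a flow map $\partial\to\operatorname{Sub}(G)$.*

*Proof.* Let $U,V\subseteq\partial$ be disjoint open sets. The closure $C$ of $q^{-1}(U)$ is clopen in $Y_0$ and misses $q^{-1}(V)$. By (3), the continuous function $z\mapsto\mu_z(C)$ is $1$ on $U$ and $0$ on $V$. So disjoint open subsets of $\partial$ have disjoint closures.

We now use Frolík's argument. Let $\theta$ be the partial homeomorphism of $\partial$ given by an open bisection. Choose a maximal open set $O\subseteq\operatorname{dom}\theta$ with $O\cap\theta O=\emptyset$. Put $O_1=O\cup\theta O\cup\theta^{-1}O$.

A fixed point in $\overline{O_1}$ would lie in both $\overline O$ and $\overline{\theta O}$, which is impossible. A non-fixed point of $\operatorname{dom}\theta\setminus\overline{O_1}$ would have a small neighbourhood that could be added to $O$, contrary to maximality. So the fixed set of $\theta$ is $\operatorname{dom}\theta\setminus\overline{O_1}$. It is thus open, as well as closed, in $\operatorname{dom}\theta$. By fact 3, $z\mapsto S_z$ is continuous. Equivariance is clear. ∎

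Put $\mathcal F=\{S_z:z\in\partial\}$. This is a boundary, and in particular a URS.

**Proof of (F1).** Fix open bisections $W_1,\dots,W_n$ from a countable base, and a rational $\varepsilon>0$. Let $V$ be the open set of $S\in\mathcal F$ that meet every $W_k$, and write $S\cap W_k=\{g_k(S)\}$. Let $V_\varepsilon$ be the set of $S\in V$ containing a finite set $F$ with
$$\sum_k|g_k(S)F\,\triangle\,F|<\varepsilon|F|.$$
This set is open. Indeed, finitely many elements of $S$ continue along bisections to elements of nearby subgroups. Equalities and inequalities between their products persist, because $G$ is étale and Hausdorff.

We show that $V_\varepsilon$ is dense in $V$. Let $V'\subseteq V$ be nonempty and open, and put
$$U=\{z:S_z\in V'\},\qquad D=\{h\in G_{x_0}:q(h)\in U\}.$$
Each $W_k$ fixes $U$ pointwise, so it permutes $D$. Take $z\in U$. The measure $\mu_z$ is invariant under each $W_k$. By (3) it is concentrated on $q^{-1}(U)\subseteq\beta D$. It is therefore a mean on $D$ invariant under these $n$ permutations.

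Følner's criterion for group actions gives a finite set $F'\subseteq D$ with $\sum_k|W_kF'\triangle F'|<\varepsilon|F'|$. Both sides are additive over the orbits of the group generated by the permutations. So we may assume that $F'$ lies in the orbit of a single $h\in D$. Put $S=S_{q(h)}\in V'$. That orbit lies in $Sh$, where $W_k$ acts as left multiplication by $g_k(S)$. Thus $F=F'h^{-1}$ shows that $S\in V_\varepsilon$.

Every member of $\mathcal F$ outside the countably many nowhere dense sets $V\setminus V_\varepsilon$ satisfies Følner's condition, and so is amenable.

**Proof of (F2).** Let $\mathcal H$ be a URS with an amenable member. Consider the pairs $(S,\nu)\in\mathcal H\times_XM(\partial)$ with $\nu$ invariant under $S$. They form a subflow, which is nonempty by amenability. Its image in $M(\partial)$ contains a point mass. Hence the flow $\{(S,z)\in\mathcal H\times_X\partial:S\le S_z\}$ is nonempty. It projects onto $\mathcal H$ by minimality.

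**Uniqueness.** Let $\mathcal F'$ also satisfy (F1) and (F2). The union of a chain of subgroups is its limit, so by Zorn's lemma $\mathcal F$ has a member $S$ maximal under inclusion. By (F2), $S\le S'\le S''$ for some $S'\in\mathcal F'$ and $S''\in\mathcal F$. Thus $S=S'$. The two minimal sets meet, so they coincide. ∎

## 4. Proof of Theorem A(b)

If some orbit in $X$ is not dense, its regular representation has a nonzero proper kernel. So assume that $G$ is minimal. Put
$$A_r=C_r^*(G),\qquad\widetilde A_r=C_r^*(G\ltimes\mathcal F),\qquad B_r=C_r^*(N|_{\mathcal F}).$$
Pull-back gives inclusions $A_r\subseteq\widetilde A_r\subseteq C_r^*(G\ltimes\partial)$. Restriction to the clopen subgroupoid $N|_{\mathcal F}$ gives a conditional expectation $E\colon\widetilde A_r\to B_r$. It is faithful, since the canonical faithful expectation onto $C_0(\mathcal F)$ factors through it.

The quotient map $\widetilde A\to\widetilde A_r$ carries $B$ onto $B_r$. An element $b\in B$ maps to zero exactly when the canonical trace of $b(S)^*b(S)$ vanishes for all $S\in\mathcal F$. This trace is continuous in $S$. By (F1), the condition says that $b(S)=0$ for all amenable $S\in\mathcal F$. Therefore
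$$\operatorname{Prim}B_r=\mathcal P_{\mathcal F}.$$
By Lemma 2.1, the action on $\mathcal P_{\mathcal F}$ is minimal if and only if $B_r$ has no nonzero proper invariant ideal.

For a boundary $Y$, let $\mathcal S(Y)$ be the set of states of $C_r^*(G\ltimes Y)$ that restrict to a point evaluation on $C_0(X)$. With the weak\* topology this is a flow, under
$$(g\varphi)(a)=\varphi(u^*au),\qquad u\in C_c(G)\text{ elementary},\ |u(g)|=1.$$
To see that this is well defined, note that the GNS vector $[u]$ depends only on $u(g)$, and does so linearly. For continuity, choose $|u|=1$ near $g$. Properness of the anchor map follows from weak\* compactness.

Restriction to $C_0(Y)$ is a flow map $\mathcal S(Y)\to M(Y)$. Consequently:

(†) *For every $y\in Y$, every nonempty subflow of $\mathcal S(Y)$ contains a state $\varphi$ with $\varphi|_{C_0(Y)}=\delta_y$.*

Such a state satisfies $\varphi(\phi a)=\phi(y)\varphi(a)=\varphi(a\phi)$ for all $\phi\in C_0(Y)$.

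**Minimality implies simplicity.** Let $I$ be a proper ideal of $A_r$. Then $I\cap C_0(X)$ corresponds to a proper open invariant subset of $X$, so it is zero. Any point evaluation on $C_0(X)$ therefore extends to a state of $A_r$ vanishing on $I$, and then to a state of $C_r^*(G\ltimes\partial)$. So the states in $\mathcal S(\partial)$ that vanish on $I$ form a nonempty subflow. By (†), choose one, $\varphi$, that restricts to some $\delta_z$.

We claim that $\varphi(f)=0$ whenever $f\in C_c(G\ltimes\partial)$ vanishes on $S_z\times\{z\}$. By a partition of unity we may take $f$ elementary. If $f$ vanishes on all arrows with source $z$, then $\varphi(f^*f)=0$, so $\varphi(f)=0$. Otherwise $f(h)\ne0$ for exactly one such arrow, and $r(h)\ne z$. Choose $\phi\in C_c(\partial)$ with $\phi(z)=1$ and $\phi(r(h))=0$. The first case gives $\varphi(f)=\varphi(\phi f)=0$.

The claim shows that $\varphi=\varphi\circ E$ on $\widetilde A_r$. The ideal $\widetilde I$ of $\widetilde A_r$ generated by $I$ is the closed span of $C_0(\mathcal F)\,I\,C_0(\mathcal F)$. So $\varphi$ vanishes on $\widetilde I$, and hence on the ideal $K=\overline{E(\widetilde I)}$ of $B_r$. It does not vanish on $C_0(\mathcal F)$, so $K$ is proper.

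Normality of $N$ gives $u^*E(a)u=E(u^*au)$ for elementary $u$. Thus $K$ is invariant, and minimality forces $K=0$. Since $E$ is faithful, $I=0$.

**Simplicity implies minimality.** Suppose that $A_r$ is simple, and let $K$ be a proper invariant ideal of $B_r$. By Lemma 2.1, the closed span $\widetilde I$ of $K\widetilde A_r$ is an ideal. It is proper because $E(\widetilde I)\subseteq K$. As $A_r$ is simple and contains an approximate unit of $\widetilde A_r$, we have $A_r\cap\widetilde I=0$.

Each state $\tau_x\colon f\mapsto f(x)$ of $A_r$ therefore extends to a state of $\widetilde A_r$ vanishing on $\widetilde I$. The map $x\mapsto\tau_x$ is continuous and equivariant. So all these extensions together form a nonempty subflow of $\mathcal S(\mathcal F)$.

By (†), for each $S\in\mathcal F$ one such extension $\varphi$ restricts to $\delta_S$. Then $\varphi(j(f)\phi)=f(p(S))\phi(S)$, so $\varphi$ is evaluation at the unit $S$. Thus the canonical faithful expectation onto $C_0(\mathcal F)$ vanishes on $\widetilde I$. Hence $K=0$. ∎

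**Recovering [ABS].** Suppose that $G$ is minimal with amenable isotropy groups, and that the interior $\mathcal I$ of the isotropy is closed. This holds for minimal Deaconu–Renault groupoids [ABS, §3]. Then $x\mapsto\mathcal I_x$ is a flow map, so its image is a URS. By Baire's theorem, $\mathcal I_x=G_x^x$ for some $x$, and (F2) forces this group to belong to $\mathcal F$. Hence $\mathcal F=\{\mathcal I_x:x\in X\}$ and $\mathcal P_{\mathcal F}=\operatorname{Prim}C^*(\mathcal I,L)$. Theorem A becomes the criterion of [ABS].

## 5. Proof of Theorem B

We no longer assume that $G$ is minimal. For a representation $\pi$ of $\widetilde A$, let $\operatorname{supp}\pi\subseteq\mathcal P$ be the hull of $B\cap\ker\pi$. It is invariant by Lemma 2.1. For open $U\subseteq\mathcal P$, let $B_U=K_{\mathcal P\setminus U}$ be the corresponding ideal.

**Lemma 5.1.**

(a) *If $\pi(B_U)$ acts nondegenerately, then $U\cap\operatorname{supp}\pi$ is dense in $\operatorname{supp}\pi$.*

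(b) *If $\pi$ is irreducible, the points with dense orbit are comeagre in $\operatorname{supp}\pi$.*

*Proof.* An open set $V$ meets $\operatorname{supp}\pi$ exactly when $\pi(B_V)\ne0$. In the situation of (a), this implies $\pi(B_VB_U)\ne0$. So $V\cap U$ meets $\operatorname{supp}\pi$.

For (b), let $V$ be an open set meeting $\operatorname{supp}\pi$. By Lemma 2.1, the essential subspace of $\pi(B_{GV})$ is invariant under $\pi(\widetilde A)$. It is nonzero, so it is the whole space. By (a), $GV\cap\operatorname{supp}\pi$ is dense in $\operatorname{supp}\pi$. Now intersect these sets over a countable base. ∎

**Lemma 5.2.** *If $G$ is amenable, then $\widetilde I_{\operatorname{supp}\pi}\subseteq\ker\pi$ for every representation $\pi$ of $\widetilde A$.*

*Proof.* Let $\kappa\colon H\to Q=H/N$ be the quotient map. Since $N$ is open, $\kappa$ is open. It is injective on bisections, so it is a local homeomorphism and $Q$ is étale. Since $N$ is closed, $Q$ is Hausdorff. Summation over fibres, denoted $\kappa_*$, maps the compactly supported continuous scalar functions on $H$ onto those on $Q$.

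Pull the functions $\xi_n$ of fact 2 back to $H$. They remain compactly supported, because $p$ is proper. Put
$$\eta_n=(\kappa_*\xi_n^2)^{1/2},\qquad m_n(\gamma)=\sum_{\delta\in Q^{r(\gamma)}}\eta_n(\delta)\eta_n(\gamma^{-1}\delta).$$
Each $m_n$ is continuous, compactly supported and positive definite. By the Cauchy–Schwarz inequality,
$$\sum_{h\in H^{r(g)}}\xi_n(h)\xi_n(g^{-1}h)\ \le\ m_n(\kappa(g))\ \le\ 1.$$
So $m_n\circ\kappa\to1$ uniformly on compact sets.

Let $\Phi_n$ be pointwise multiplication by $m_n\circ\kappa$. In each regular representation, it is Schur multiplication by a positive semidefinite kernel with diagonal at most $1$. It therefore extends to a contraction of $C_r^*(H)=\widetilde A$. We have $\Phi_n(a)\to a$ for elementary $a$, and hence for all $a$.

Fix $n$ and write $m_n=\kappa_*c$. By a partition of unity, $c(h)=\sum_iu_i(h)w_i(h)^*$ is a finite sum in which $u_i$ and $w_i$ are elementary and supported in the same bisection. For $a\in C_c(H)$, the convolution formula gives
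$$\big(u_iE(w_i^*a)\big)(g)=\sum_{h\in gN}u_i(h)w_i(h)^*\,a(g).$$
By continuity,
$$\Phi_n(a)=\sum_iu_iE(w_i^*a)\qquad(a\in\widetilde A).$$
If $a\in\widetilde I_{\operatorname{supp}\pi}$, then (1) gives $E(w_i^*a)\in B\cap\ker\pi$. Thus $\Phi_n(a)\in\ker\pi$ for every $n$, and so $a\in\ker\pi$. ∎

Fix $x\in X$ and put $\Gamma=G_x^x$. The constructions of Section 2 apply to the groupoid $\Gamma$. Denote the results by $H_\Gamma$, $\widetilde A_\Gamma$, $B_\Gamma$ and $j_\Gamma$. Then $H_\Gamma$ is the reduction of $H$ to $p^{-1}(x)=\operatorname{Sub}(\Gamma)$. Restriction gives a surjection $R\colon B\to B_\Gamma$, which identifies $\operatorname{Prim}B_\Gamma$ with $\{(S,P)\in\mathcal P:S\le\Gamma\}$.

**Lemma 5.3.** *Let $\pi$ represent $\widetilde A$, and let $e$ be the spectral projection of $\pi\circ j|_{C_0(X)}$ at $x$. There is a representation $\pi_x$ of $\widetilde A_\Gamma$ on the range of $e$ such that*
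$$\pi_x(f|_{H_\Gamma})=e\pi(f)e\qquad(f\in C_c(H)).$$

*Proof.* Suppose that $f$ is supported over an open bisection $W$ of $G$. Then $f^*f$ is a function on $\operatorname{Sub}(G)$. So $\pi(f)e=0$ if $f$ vanishes over $G_x$.

If $g\in W$ has source $x$, apply this to $j(\phi)f-\phi(r(g))f$ for $\phi\in C_c(X)$. We obtain
$$\pi(j(\phi))\pi(f)e=\phi(r(g))\,\pi(f)e.$$
Hence $e\pi(f)e=0$ if $g\notin\Gamma$, and $e\pi(f)e=\pi(f)e$ if $g\in\Gamma$.

A partition of unity now shows that $e\pi(f)e$ depends only on $f|_{H_\Gamma}$, for every $f\in C_c(H)$. By Tietze's theorem, $C_c(H_\Gamma)$ is spanned by restrictions of sections supported over bisections that meet $\Gamma$. On such sections, both restriction and compression by $e$ preserve products and adjoints. ∎

**Proof of Theorem B(a).** The ideal $\operatorname{Ind}(x,J)$ lies in the closure of $\operatorname{Ind}\Omega$ exactly when it contains $I_\Omega=I_{\overline\Omega}$. If $(S,P)\in\overline\Omega$ satisfies $S\le\Gamma$ and $\operatorname{Ind}_S^\Gamma P\subseteq J$, then induction in stages gives
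$$I_{\overline\Omega}\subseteq\operatorname{Ind}_S^GP\subseteq\operatorname{Ind}_\Gamma^GJ.$$

Conversely, suppose that $I_\Omega\subseteq\operatorname{Ind}_\Gamma^GJ$. Choose a pure state $\psi$ of $C^*(\Gamma)$ whose GNS representation has kernel $J$. The state $\psi\circ\vartheta_\Gamma$ of $A$ vanishes on $I_\Omega$. By (1), $A/I_\Omega$ embeds in $\widetilde A/\widetilde I_\Omega$, so the state extends to the latter algebra. Let $(\pi,v)$ be the GNS pair of an extension.

The state restricts to $\delta_x$ on $C_0(X)$, so $ev=v$. By Lemma 5.3, the vector state of $v$ in $\pi_x\circ j_\Gamma$ is $\psi$.

The states of the unital algebra $\widetilde A_\Gamma$ that vanish on $\ker\pi_x$ and pull back to $\psi$ therefore form a nonempty compact face of the state space. Take an extreme point, and let $\pi'$ be its irreducible GNS representation. Then
$$\ker\pi_x\subseteq\ker\pi',\qquad j_\Gamma^{-1}(\ker\pi')\subseteq J.$$

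By (2), $\pi$ vanishes on $K_\Omega$. Since $\pi_x(R(b))=e\pi(b)e$, the representation $\pi'$ vanishes on $R(K_\Omega)$. Thus $\operatorname{supp}\pi'\subseteq\overline\Omega$.

Now apply Lemmas 5.1 and 5.2 to the amenable groupoid $\Gamma$. The first gives a pair $(S,P)\in\operatorname{supp}\pi'$ whose $\Gamma$-orbit is dense in $\operatorname{supp}\pi'$. The second, together with the remark after (1), gives $\operatorname{Ind}_S^{H_\Gamma}P\subseteq\ker\pi'$. Taking preimages under $j_\Gamma$ yields $\operatorname{Ind}_S^\Gamma P\subseteq J$. ∎

**Proof of Theorem B(b).** We follow the restriction–induction scheme of Sauvageot and Gootman–Rosenberg, as used in [Ren, IW].

Let $\pi$ be an irreducible representation of $A$. Its matrix coefficients are given locally by Radon measures. So $\pi$ extends to the bounded Borel sections with compact support. The extension takes uniformly bounded, pointwise convergent sequences supported in a fixed compact set to weakly convergent sequences. It is a $*$-homomorphism, by dominated convergence in one variable at a time.

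The map $\iota(x)=G_x^x$ from $X$ to $\operatorname{Sub}(G)$ is equivariant. It is Borel, since $\{x:G_x^x\cap C\ne\emptyset\}$ is compact for compact $C\subseteq G$, and open subsets of $G$ are $\sigma$-compact. For $f\in C_c(H)$, put
$$f^\flat(g)=f(g,\iota(s(g))),\qquad\widetilde\pi(f)=\pi(f^\flat).$$
This defines a representation of $\widetilde A$ with $\widetilde\pi\circ j=\pi$. In particular, it is irreducible. Put $\Delta=\operatorname{supp}\widetilde\pi$.

Choose a refining sequence of finite Borel partitions $\mathcal D_n$ of $X$ that separates points. The sections $\sum_{D\in\mathcal D_n}1_Df^\flat1_D$ converge pointwise to the restriction of $f^\flat$ to the isotropy. That restriction is $E(f)^\flat$. Compression to a block diagonal is contractive, so
$$\|\widetilde\pi(E(f))\|\le\|\widetilde\pi(f)\|.$$
Hence $E(\ker\widetilde\pi)\subseteq K_\Delta$, and (1) gives $\ker\widetilde\pi\subseteq\widetilde I_\Delta$. Lemma 5.2 gives equality. Thus $\ker\pi=I_\Delta$. By Lemma 5.1(b), $\ker\pi=\operatorname{Ind}_S^GP$ for a comeagre set of $(S,P)\in\Delta$.

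It remains to choose such a pair in $\mathcal P_0$. The complement of $\iota(X)$ is $\sigma$-compact, because it is the image in $\operatorname{Sub}(G)$ of the closed set
$$\{(g,S)\in H:r(g)=s(g),\ g\notin S\}.$$
Let $C$ be a compact subset of this complement. Choose continuous compactly supported functions $\phi_n\ge0$ increasing to the indicator of $\operatorname{Sub}(G)\setminus C$. Then $\widetilde\pi(\phi_n)=\pi(\phi_n\circ\iota)\to1$ strongly. By Lemma 5.1(a), the open set $\{(S,P)\in\Delta:S\notin C\}$ is dense in $\Delta$. So $\mathcal P_0\cap\Delta$ is comeagre in $\Delta$. Baire's theorem now proves that $\operatorname{Ind}$ is onto.

Finally, ideals correspond to closed subsets of $\operatorname{Prim}A$. By surjectivity, these correspond to their preimages in $\mathcal P_0$. By (a), the preimages are exactly the invariant sets with $\Omega=\Omega^\sharp$. ∎

## 6. Proof of Theorem C

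We first recall the classical description of the ideals of $C^*(\Gamma)$ for abelian $\Gamma=G_x^x$ (compare [Gre]).

Conjugation by a unit vector of $L_h$ is the dual action of a character of $\Gamma$. These characters form a subgroup of $\widehat\Gamma$ with annihilator $Z_x$, so they are dense in $Z_x^\perp$. Every ideal is therefore invariant under the compact group $Z_x^\perp$. Averaging over this group is the map $\vartheta_{Z_x}$, and averaging is faithful on every quotient.

It follows that every ideal is generated by its intersection with the central subalgebra $C^*(Z_x)$. So the primitive ideals are the ideals $J_\chi$ generated by $\ker\chi$, for the characters $\chi$ of $C^*(Z_x)$. Moreover, an ideal $I$ lies in $J_\chi$ exactly when $\chi$ vanishes on $I\cap C^*(Z_x)$.

**Necessity of (∗).** By Theorem B and second countability, some sequence $\omega_n=(x_n,\chi_n)$ in $\Omega$ converges in $\mathcal P$ to a pair $(S,P)$ with $S\le\Gamma$ and $\operatorname{Ind}_S^\Gamma P\subseteq J_\chi$. In particular, $x_n\to x$ and $G_{x_n}^{x_n}\to S$.

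Let $v_n\to v$ be as in (∗). Then $v\in L|_S$. It suffices to show that every subsequential limit $c$ of $\chi_n(v_n)$ equals $\chi(v)$. Choose an elementary $b\in C_c(N)$ with $b(S)=v$, and $\phi\in C_c(\operatorname{Sub}(G))$ equal to $1$ near $S$. Along the subsequence, the norm of $b-c\phi$ modulo $\omega_n$ tends to zero. Lower semicontinuity gives $v-c1\in P$. Since $v$ is central in $C^*(\Gamma)$, we get $v-c1\in\operatorname{Ind}_S^\Gamma P\subseteq J_\chi$. Thus $c=\chi(v)$.

**Sufficiency of (∗).** Pass to a subsequence along which $Z_{x_n}\to\Lambda\le\Gamma$ and the characters $b\mapsto\chi_n(b(Z_{x_n}))$ of $B$ converge weak\*. The limit has the form $b\mapsto\eta(b(\Lambda))$ for a character $\eta$ of $C^*(\Lambda)$. So $(Z_{x_n},\ker\chi_n)\to(\Lambda,\ker\eta)$ in $\mathcal P$. By (∗), $\eta=\chi$ over $\Lambda\cap Z_x$.

By centrality, $J_{\chi_n}$ is contained in the ideal of $C^*(G_{x_n}^{x_n})$ induced from $\ker\chi_n$. Hence $I_\Omega\subseteq\operatorname{Ind}_{Z_{x_n}}^G\ker\chi_n$ for all $n$. By (1), $I_\Omega\subseteq\operatorname{Ind}_\Lambda^G\ker\eta$. It remains to show that $I=\operatorname{Ind}_\Lambda^\Gamma\ker\eta$ is contained in $J_\chi$.

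Use $\chi$ to trivialise $L$ over $Z_x$. Then $C^*(Z_x)=C(\widehat{Z_x})$, and $\chi$ is evaluation at the identity. The state $\eta\circ\vartheta_\Lambda$ vanishes on $I$. On $C(\widehat{Z_x})$ it is the Haar measure of $(\Lambda\cap Z_x)^\perp$, whose support contains the identity. So $\chi$ vanishes on $I\cap C^*(Z_x)$, as required. ∎

**Deaconu–Renault groupoids.** Let $T$ be any action of $\mathbb N^k$ on $X$ by local homeomorphisms, and let $\sigma$ be a continuous 2-cocycle on $G_T$. Regard the isotropy group at $x$ as a subgroup of $\mathbb Z^k$, with restricted cocycle $\sigma_x$. The data in Theorem C are then as follows.

- The group $Z_x$ is $\{a:\sigma_x(a,b)=\sigma_x(b,a)\text{ for all }b\}$.
- A character is a map $\chi\colon Z_x\to\mathbb T$ with $\chi(a)\chi(b)=\sigma_x(a,b)\chi(a+b)$.
- An arrow $\gamma$ from $x$ to $y$ acts by
$$(\gamma\chi)(a)=\sigma((y,a,y),\gamma)\,\overline{\sigma(\gamma,(x,a,x))}\,\chi(a).$$
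- Condition (∗) says that $x_n\to x$ and that the following holds whenever $T^lx=T^mx$ and $l-m\in Z_x$. Along those $n$ with $T^lx_n=T^mx_n$ and $l-m\in Z_{x_n}$, we have $\chi_n(l-m)\to\chi(l-m)$.

## 7. Proof of Theorem D

We define even integers $k_n$ recursively, starting with $k_1=4$. Let $\widetilde\Gamma_n$ be the group of signed permutation matrices of size $k_n$. Put $\Gamma_n=\widetilde\Gamma_n/\{\pm1\}$ and $d_n=|\Gamma_n|$, which is even.

Let $\lambda_n$ be the representation of $\widetilde\Gamma_n$ induced from the nontrivial character of $\{\pm1\}$. It consists of signed permutation matrices of size $d_n$. Its underlying permutation action is the regular action of $\Gamma_n$.

Put $m_n=2^nd_n$ and $k_{n+1}=m_nk_n+d_n$. Embed $\widetilde\Gamma_n$ in $\widetilde\Gamma_{n+1}$ by
$$g\mapsto g^{\oplus m_n}\oplus\lambda_n(g).$$
These embeddings send $-1$ to $-1$. The union is a central extension of the locally finite group $\Gamma=\bigcup_n\Gamma_n$ by $\{\pm1\}$. Let $\sigma$ be a cocycle for this extension.

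The algebra $C_r^*(\Gamma,\sigma)$ is the closure of the increasing union of the finite-dimensional algebras $A_n=C^*(\Gamma_n,\sigma)$. Representations of $A_n$ are the representations of $\widetilde\Gamma_n$ that send $-1$ to $-1$.

**Simplicity.** Let $\rho$ be a nonzero representation of $A_{n+1}$. The characters of the diagonal subgroup of $\widetilde\Gamma_{n+1}$ are indexed by the subsets $D\subseteq\{1,\dots,k_{n+1}\}$. Since $\rho(-1)=-1$, some subset of odd size $l$ occurs in $\rho$. Conjugating by permutation matrices, we see that every subset of size $l$ occurs. As $k_{n+1}$ is even, $1\le l\le k_{n+1}-1$.

We choose a subset $D$ of size $l$ as follows. If $l\le m_nk_n+1$, let $D$ contain exactly one of the last $d_n$ coordinates. Otherwise let it contain all but one of them, which is possible because $0\le l-(d_n-1)\le m_nk_n$.

The group $\Gamma_n$ acts freely on the last $d_n$ coordinates, so $D$ has trivial stabiliser in $\Gamma_n$. Take a nonzero vector $v$ of weight $D$. As $g$ runs through representatives of $\Gamma_n$, the vectors $\rho(g)v$ have distinct weights and so are linearly independent. Thus $\rho$ is faithful on $A_n$.

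Every nonzero representation of $C_r^*(\Gamma,\sigma)$ is therefore isometric on every $A_n$, and hence faithful. So the algebra is simple.

**A second trace.** The normalised matrix trace on $\widetilde\Gamma_n$ defines a tracial state $\operatorname{tr}_n$ of $A_n$. For $g\in\widetilde\Gamma_n\setminus\{\pm1\}$, the matrix $\lambda_n(g)$ has zero diagonal. Hence
$$\operatorname{tr}_{n+1}(g)=t_n\operatorname{tr}_n(g),\qquad t_n=\frac{m_nk_n}{k_{n+1}}\ge1-2^{-n}.$$
So the states $\operatorname{tr}_n$ converge on $\bigcup_nA_n$, and the limit extends to a tracial state $\tau$ of $C_r^*(\Gamma,\sigma)$. For $g=\operatorname{diag}(1,1,1,-1)\in\widetilde\Gamma_1$ we have $\tau(g)=\frac12\prod_nt_n>0$. The canonical trace vanishes on $g$, so the two traces differ. ∎
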